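\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\lin}{u_{\mathrm{lin}}}
\newcommand{\II}{\mathcal I}
\newcommand{\RR}{\mathcal R}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[An exponential bound for the energy-critical NLS]
{An exponential spacetime bound for the defocusing energy-critical nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions of energy $E$ to the defocusing energy-critical nonlinear Schr\"odinger equation in
$\R_t\times\R^n_x$, $n\geq3$, have $L^{\frac{2(n+2)}{n-2}}_{t,x}$-norm at most $C\exp(CE^C)$. No symmetry is assumed.
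The proof uses neither induction on energy nor compactness.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the size of solutions to
\begin{equation}\label{nls}
\begin{cases}
iu_t+\Delta u=|u|^{\frac4{n-2}}u\\
u(0)=u_0\in\dot H^1(\R^n)
\end{cases}
\end{equation}
in dimensions $n\geq3$. The energy
$$
E(u)=\int_{\R^n}\Bigl(\tfrac12|\nabla u(t,x)|^2+\tfrac{n-2}{2n}|u(t,x)|^{\frac{2n}{n-2}}\Bigr)dx
$$
is conserved. Both it and the equation are invariant under the scaling
$u\mapsto\lambda^{\frac{n-2}2}u(\lambda^2t,\lambda x)$, and so is the scattering size
$$
S(u):=\int_\R\int_{\R^n}|u(t,x)|^{\frac{2(n+2)}{n-2}}\,dx\,dt.
$$

For radial data, global existence was proved by Bourgain \cite{B99} ($n=3,4$) and Grillakis \cite{G} ($n=3$).
Bourgain's induction on energy bounds $S(u)$ by a tower of exponentials of height $E(u)^C$. Tao \cite{T} treated radial
data in all dimensions and lowered the bound to $C\exp(CE(u)^C)$.

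For general data, the estimate $S(u)\leq C(E(u))$ is due to Colliander, Keel, Staffilani, Takaoka, and Tao \cite{CKSTT}
for $n=3$, to Ryckman and Visan \cite{RV} for $n=4$, and to Visan \cite{V} for $n\geq5$. These proofs invoke induction on
energy several times, and the resulting function $C(E)$ is of tower type or worse; see \cite[Section~8]{RV}. The later
proofs in \cite{KVclay,KV,V4} argue by compactness and give no explicit bound. The same is true of the recent work
\cite{SZ} on the focusing problem. Tao points out in \cite{T} that his counting argument does not appear to be compatible
with the interaction Morawetz inequality, on which the nonradial theory rests. To our knowledge, no bound by a fixed
number of exponentials was known for general data in any dimension.

We show that a single exponential suffices in every dimension.

\begin{theorem}\label{main}
Let $n\geq3$. There is a constant $C$, depending only on $n$, with the following property. If $E\geq2$ and
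$E(u_0)\leq E$, then \eqref{nls} has a unique global solution $u\in C_t^0\dot H^1_x\cap L^{\frac{2(n+2)}{n-2}}_{t,x}$, and
\begin{equation}\label{bound}
\int_\R\int_{\R^n}|u(t,x)|^{\frac{2(n+2)}{n-2}}\,dx\,dt\leq\exp(E^C).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
In the setting of Theorem~\ref{main}, $\|\nabla u\|_{L^a_tL^b_x(\R\times\R^n)}\leq\exp(E^C)$ for every admissible pair
$(a,b)$, and $u$ scatters in $\dot H^1_x$ in both time directions.
\end{corollary}

We do not use the large data results of \cite{CKSTT,RV,V}, so the argument also gives a new proof of them.

One would most like to have a polynomial on the right-hand side of \eqref{bound}. We neither prove nor disprove such a
bound. In the opposite direction we have only the following elementary fact, proved in the appendix.

\begin{proposition}\label{lower}
For all sufficiently large $E$ there is a solution of energy $E$ with $S(u)\geq cE^{1+\frac1n}$, where $c=c(n)>0$.
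\end{proposition}

\subsection{Outline of the proof of Theorem~\ref{main}}
Throughout the paper,
$$
p:=\tfrac4{n-2},\qquad F(z):=|z|^pz,\qquad 2^*:=\tfrac{2n}{n-2},\qquad q:=\tfrac{2(n+2)}n,\qquad
q_*:=\tfrac{2(n+2)}{n-2}.
$$
We use the following facts from the local theory; see \cite{CW,TV} and \cite[Section~3]{V}. There is a unique
maximal-lifespan solution. On compact subintervals of its lifespan, the energy is conserved and $\nabla u$ lies in every
admissible Strichartz space. The solution continues as long as its $L^{q_*}_{t,x}$-norm stays finite. In view of the
Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
\|v\|_{L^{q_*}_{t,x}}\lesssim\|v\|_{L^\infty_tL^{2^*}_x}^{2/n}\|\nabla v\|_{L^q_{t,x}}^{q/q_*},
\end{equation}
it therefore suffices to prove
\begin{equation}\label{goal}
\|\nabla u\|_{L^q_{t,x}(I\times\R^n)}\leq\exp(E^C)
\end{equation}
for every solution $u$ of energy at most $E$ on a compact interval $I$. Corollary~\ref{cor} then follows from
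$\|\nabla F(u)\|_{L^{q'}_{t,x}}\lesssim\|u\|^p_{L^{q_*}_{t,x}}\|\nabla u\|_{L^q_{t,x}}$ and the Strichartz inequality.
We fix such a solution from now on.

In \cite{CKSTT,RV,V}, induction on energy guarantees that the low frequencies of the solution have small energy at all
times. We work instead with low frequencies that are small in a spacetime norm, and use the pigeonhole principle at a
single time: at most $E^C$ dyadic scales can carry energy greater than $E^{-C'}$. The need to search through $E^C$ dyadic
scales is the source of the exponential in \eqref{bound}.

Section~2 collects linear estimates. In Section~3 we bound the errors in the interaction Morawetz inequality of
\cite{CKSTT04} when it is applied to $u$ minus a low-frequency background.

In Section~4 we take $n\geq4$ and show that a frequency gap present at one time persists for as long as the frequencies
below it stay small in spacetime. This is a single bootstrap for the mass, the Morawetz norm, and a Strichartz norm of the
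high frequencies. Its ingredients are modelled on the frequency-localized estimates of \cite{CKSTT,RV,V} and the long-time
Strichartz estimates of \cite{D,KV,V4}. In particular, the splitting of the high frequencies into an admissible and a
non-admissible part comes from \cite{V}, and the use of $L^3_{t,x}$ for $n=4$ comes from \cite{RV}. In Section~5 we deduce
\eqref{goal} by a nested interval argument in the spirit of \cite{B99,T}.

For $n=3$ the very low frequencies are not controlled in $L^2_tL^\infty_x$, and that bootstrap does not close. In Section~6
we take the background to be a free wave, which we renew at each dyadic scale. We find that $u$ can concentrate only near
those times and scales at which one fixed free wave concentrates. The comparison with a fixed free wave, the local mass
estimate, and the treatment of the distant past follow \cite{B99,G,T}. Control of the nonlinearity in $L^2_tL^1_x$ by the
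Morawetz norm also plays a role in \cite{KV,SZ}. Morawetz estimates for a solution minus a free wave have been used for
random data; see \cite{KMV}.

\subsection{Notation}
We write $X\lesssim Y$ if $X\leq CY$, and $X\lessapprox Y$ if $X\leq E^CY$. In both cases $C$ depends only on $n$. Since
$E\geq2$, the first relation implies the second. The norm of $L^r(\R^n)$ is $\|\cdot\|_r$, and $L^{r,q}$ is the Lorentz
space.

Fix a smooth radial function $0\leq\varphi\leq1$ that equals $1$ for $|\xi|\leq1$ and vanishes for $|\xi|\geq2$. For
$N\in2^{\mathbb Z}$, let $P_{\leq N}$ be the multiplier with symbol $\varphi(\xi/N)$, and put $P_{>N}=1-P_{\leq N}$ and
$P_N=P_{\leq N}-P_{\leq N/2}$. We abbreviate $g_{\leq N}=P_{\leq N}g$, and so on. Frequencies are always dyadic, and
Bernstein's inequalities are used freely. We will also use that
\begin{equation}\label{kernel}
P_{>1}g=\sum_jk_j*\partial_jg,
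\end{equation}
where the kernels $k_j$ have an integrable, radially decreasing majorant.

\section{Strichartz and Sobolev inequalities}

A pair $(a,b)$ is \emph{admissible} if $2\leq a\leq\infty$ and $\frac2a+\frac nb=\frac n2$. Examples are $(q,q)$ and
$(2,2^*)$.

\begin{lemma}[Strichartz, \cite{KT}]\label{str}
Let $(i\partial_t+\Delta)v=G_1+\dots+G_k$ on an interval containing $t_1$. For any admissible pairs $(a,b)$ and
$(a_j,b_j)$,
$$
\|v\|_{L^a_tL^b_x}\lesssim\|v(t_1)\|_2+\sum_j\|G_j\|_{L^{a_j'}_tL^{b_j'}_x}.
$$
\end{lemma}

We also need an inhomogeneous estimate of the type studied in \cite{F,Ta,Vi}. The time exponent in our application
exceeds the space exponent, which is why Lorentz spaces appear. We include the proof, which follows the method of
\cite{KT,F}.

\begin{lemma}\label{exotic}
Suppose $\sigma:=\frac12-\frac1r$ satisfies $\frac1{2(n-1)}<\sigma<\frac1n$, and let $\frac1\rho=\frac1r+\frac2n$. Then
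$$
\Bigl\|\int_{t_1}^te^{i(t-s)\Delta}G(s)\,ds\Bigr\|_{L^q_tL^{r,q}_x}\lesssim\|G\|_{L^q_tL^{\rho,q}_x}.
$$
\end{lemma}

\begin{proof}
By time reversal it suffices to bound $\sum_{j\in\mathbb Z}T_j$, where $T_jG(t)$ is the integral of $e^{i(t-s)\Delta}G(s)$
over $2^j<t-s\leq2^{j+1}$. The estimate
$$
\|T_0G(t)\|_b\lesssim\|G\|_{L^q([t-2,t-1];L^a)}
$$
holds when $(\frac1a,\frac1b)$ is $(1,0)$, $(\frac12,\frac12)$, or $(\frac12+\frac1n,\frac12)$. These three cases follow
from the dispersive inequality, unitarity, and Lemma~\ref{str}, respectively. By interpolation it holds on the triangle
with these vertices. Integrating in $t$ and rescaling, we obtain on that triangle
$$
\|T_j\|_{L^q_tL^a_x\to L^q_tL^b_x}\lesssim2^{j(1-\frac n2(\frac1a-\frac1b))}.
$$
The point $(\frac1\rho,\frac1r)$ has barycentric coordinates $2\sigma$, $2(n-1)\sigma-1$, $2-2n\sigma$, so it is an interior
point.

For small $\eps>0$ and $0<\theta<1$, put $\frac1{r_\pm}=\frac1r\pm\eps$, $X_\pm=L^q_tL^{r_\pm}_x$, and
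$\frac1{\rho_\theta}=\frac1\rho+(2\theta-1)\eps$. Then $T_j$ maps $L^q_tL^{\rho_\theta}_x$ to $X_-$ with norm
$O(2^{-jn\eps\theta})$, and to $X_+$ with norm $O(2^{jn\eps(1-\theta)})$. Splitting the sum at an arbitrary index shows
that $\sum T_j$ maps $L^q_tL^{\rho_\theta}_x$ to the real interpolation space $(X_-,X_+)_{\theta,\infty}$. Apply the functor
$(\cdot,\cdot)_{1/2,q}$ to the cases $\theta=\frac14$ and $\theta=\frac34$. The claim follows from the reiteration theorem and
the identity $(L^q(A_0),L^q(A_1))_{1/2,q}=L^q((A_0,A_1)_{1/2,q})$; see \cite{BL}.
\end{proof}

Next we recall the refined Sobolev inequality of \cite{GMO}.

\begin{lemma}\label{refined}
If $v\in\dot H^1$ and $\|v_{\leq R}\|_\infty\leq\eta R^{\frac{n-2}2}$ for all $R$, then
$\|v\|_{2^*}\lesssim\eta^{\frac2n}\|\nabla v\|_2^{\frac{n-2}n}$.
\end{lemma}

\begin{proof}
By \eqref{kernel}, $|v|\lesssim\eta R^{\frac{n-2}2}+R^{-1}\mathcal M(\nabla v)$, where $\mathcal M$ is the maximal function.
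Optimizing in $R$ gives $|v|\lesssim\eta^{\frac2n}\mathcal M(\nabla v)^{\frac{n-2}n}$.
\end{proof}

Finally, let $g$ be a finite-energy solution of \eqref{nls} or of the free equation, and let $\chi$ be a real cutoff. The
continuity equation $\partial_t|g|^2=-2\nabla\cdot\Im(\bar g\nabla g)$ yields the local mass estimate (see \cite{G,T})
\begin{equation}\label{locmass}
\Bigl|\frac d{dt}\|\chi g(t)\|_2\Bigr|\leq2\|\nabla\chi\|_\infty\|\nabla g(t)\|_2.
\end{equation}

\section{The interaction Morawetz inequality relative to a background}

Let $J\subset I$ be a compact interval and let $t_1\in J$. We write $u=\ell+h$, where either
$$
\ell=u_{\leq1}\qquad\text{or}\qquad\ell=e^{i(t-t_1)\Delta}u_{\leq1}(t_1).
$$
In both cases $\|\nabla\ell(t)\|_2+\|\nabla h(t)\|_2\lesssim E^{1/2}$, and
\begin{equation}\label{heq}
(i\partial_t+\Delta)h=f+e,\qquad f:=F(u)-F(\ell),\qquad e:=F(\ell)-(i\partial_t+\Delta)\ell.
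\end{equation}
Note that
\begin{equation}\label{fbound}
|f|\lesssim|h|^{1+p}+|h||\ell|^p.
\end{equation}
By the local theory, $h\in C^0_tH^1_x\cap L^2_tW^{1,2^*}_x$ and $f,e\in L^2_tW^{1,\frac{2n}{n+2}}_x$ on $J$. Define
$$
\II(t):=\|h(t)\|_4^4\quad(n=3),\qquad
\II(t):=\iint\frac{|h(t,x)|^2|h(t,y)|^2}{|x-y|^3}\,dx\,dy\quad(n\geq4),
$$
and
\begin{gather*}
m:=\sup_{t\in J}\|h(t)\|_2,\qquad K:=\int_J\II(t)\,dt,\\
\begin{aligned}
\RR:=\int_J\int_{\R^n}\Bigl[|h|^2|\ell|^p+\mathbf 1_{p>1}|h|^{1+p}|\ell|
&+\bigl(|h|^{1+p}+|h||\ell|^p\bigr)|\nabla\ell|\\
&+|h|\bigl(|e|+|\nabla e|\bigr)\Bigr]dx\,dt.
\end{aligned}
\end{gather*}

\begin{proposition}\label{mor}
With this notation,
$$
m^2\leq\|h(t_1)\|_2^2+C\RR\qquad\text{and}\qquad K\lessapprox m^3+(m+m^2)\RR.
$$
\end{proposition}

\begin{proof}
Let $\mathcal N=f+e$. Since $f=|u|^ph+(|u|^p-|\ell|^p)\ell$, we have
$|\Im(f\bar h)|\leq\bigl||u|^p-|\ell|^p\bigr||\ell||h|$. This is $O(|h|^2|\ell|^p)$ where $2|h|\leq|\ell|$. Elsewhere it is
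$O(|h|^{1+p}|\ell|)$, which is again $O(|h|^2|\ell|^p)$ if $p\leq1$. Hence
\begin{equation}\label{massbr}
\int_J\int_{\R^n}|\Im(\mathcal N\bar h)|\,dx\,dt\lesssim\RR,
\end{equation}
and the first claim follows from $\partial_t\|h\|_2^2=2\int\Im(\mathcal N\bar h)\,dx$.

Write $\{a,b\}=\Re(a\nabla\bar b-b\nabla\bar a)$. The interaction Morawetz inequality for a solution of
$(i\partial_t+\Delta)h=\mathcal N$ states that, for some $c_n>0$,
\begin{multline}\label{IM}
c_nK+2\int_J\iint|h(t,y)|^2\frac{x-y}{|x-y|}\cdot\{\mathcal N,h\}(t,x)\,dx\,dy\,dt\\
\leq4m\|\nabla h\|_{L^\infty_tL^2_x}\Bigl(m^2+\int_J\int_{\R^n}|\Im(\mathcal N\bar h)|\,dx\,dt\Bigr).
\end{multline}
See \cite[Section~5.1]{V} for $n\geq4$, and \cite{CKSTT04} and \cite[Proposition~6.2]{KV} for $n=3$. To justify
\eqref{IM} at our level of regularity, apply it to $h_{\leq R}$ and let $R\to\infty$, using the bounds on $h$, $f$, and $e$
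noted above.

Let $G(z)=|z|^{2^*}/2^*$, so that $\nabla G(u)=\Re(F(u)\nabla\bar u)$, and set
$$
\Pi:=\Re(f\bar h)-2\bigl[G(u)-G(\ell)-\Re(F(\ell)\bar h)\bigr].
$$
From $\{f,h\}=2\Re(f\nabla\bar h)-\nabla\Re(f\bar h)$ and $\{e,h\}=\nabla\Re(e\bar h)-2\Re(h\nabla\bar e)$ we get
$$
\{\mathcal N,h\}=-\nabla\bigl(\Pi-\Re(e\bar h)\bigr)-2\Re(f\nabla\bar\ell)+2\Re(\bar h\nabla F(\ell))-2\Re(h\nabla\bar e).
$$
The last three terms contribute $O(m^2\RR)$ to \eqref{IM}.

As a function of $(h,\ell)\in\mathbb C^2$, $\Pi$ is continuous and homogeneous, and it equals $\frac2n|h|^{2^*}$ when
$\ell=0$. Thus $\Pi\geq0$ when $|\ell|\leq c|h|$. Also $|\Pi|\lesssim|h|^2(|h|+|\ell|)^p$ by Taylor's theorem. Therefore
$\Pi\geq-C|h|^2|\ell|^p$ everywhere. After an integration by parts, the gradient term contributes
$$
2(n-1)\int_J\iint\frac{|h(t,y)|^2}{|x-y|}\bigl(\Pi-\Re(e\bar h)\bigr)(t,x)\,dx\,dy\,dt.
$$
By Cauchy--Schwarz and Hardy's inequality, $\int|h(y)|^2|x-y|^{-1}dy\lesssim mE^{1/2}$. So this contribution is at least
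$-CE^{1/2}m\RR$. Together with \eqref{massbr}, this proves the second claim.
\end{proof}

\section{Persistence of frequency gaps}

In this section and the next, $n\geq4$. For a compact interval $J\subset I$ we define the scale-invariant quantities
$$
A_J(N):=\|\nabla u_{\leq N}\|_{L^q_{t,x}(J\times\R^n)},\qquad\mu_N(t):=N\|u_{>N}(t)\|_2.
$$
By Plancherel's theorem,
\begin{equation}\label{mu}
\sum_N\mu_N(t)^2\lesssim E,\qquad
\|\nabla(u_{\leq N}-u_{\leq N_0})(t)\|_2^2\lesssim\sum_{N_0\leq M\leq N}\mu_M(t)^2.
\end{equation}
The main step in the proof of \eqref{goal} is the following.

\begin{proposition}[A gap at one time gives spacetime control]\label{gap}
There is $\tau=E^{-C}$ with the following property. Let $J_0\subset I$ be a compact interval, let $t_1\in J_0$, and let
$N_0\leq N$. Suppose that
$$
A_{J_0}(N_0)\leq\tau\qquad\text{and}\qquad\sum_{N_0\leq M\leq N}\mu_M(t_1)^2\leq\tau^2.
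$$
Then $A_{J_0}(N)\leq1$, and $A_{J_0}(LN)\lesssim L^{n+1}$ for all dyadic $L\geq1$.
\end{proposition}

Until $\tau$ is chosen at the end of this section, no implicit constant depends on it.

\subsection{The setup}
Rescale so that $N=1$. Let $J\subset J_0$ be a compact interval containing $t_1$, and use the notation of Section~3 with
$\ell=u_{\leq1}$. Then
$$
e=P_{>1}F(\ell)-P_{\leq1}f,\qquad\|h(t)\|_{H^1}\lessapprox1,\qquad\|h(t_1)\|_2\leq\tau.
$$

With $Q$ ranging over the unit lattice cubes, define
$$
\|g\|_{r;a}:=\Bigl(\int_J\sum_Q\|g(t)\|_{L^a(Q)}^r\,dt\Bigr)^{1/r}.
$$
These norms obey H\"older's inequality, increase with $a$, and reduce to $L^r_{t,x}$ when $a=r$. Spatial convolution with an
$L^1$ kernel is bounded on each of them. If $g$ has spatial Fourier support in $|\xi|\leq2L$ with $L\geq1$, then
\begin{equation}\label{bern}
\|g\|_{r;\infty}\lesssim L^n\|g\|_{r;1},
\end{equation}
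because $g=P_{\leq2L}g$ and the kernel of $P_{\leq2L}$ is $O(L^n(1+|x|)^{-2n})$.

Fix $a:=\max(2,1+p)$ and note that $a\leq q\leq2^*$. Put
$$
A:=A_J(1),\qquad Z:=\|h\|_{q;a},\qquad Y:=A+Z.
$$
These quantities are finite.

\subsection{The error terms}

\begin{lemma}\label{errors}
We have $\RR\lessapprox Y^q$ and
$$
\|f\|_{q';1}+\bigl\||\ell|^ph\bigr\|_{q';a}+\|\nabla F(\ell)\|_{q';\infty}+\|e\|_{q';\infty}+\|\nabla e\|_{q';\infty}
\lessapprox Y^{q-1}.
$$
\end{lemma}

\begin{proof}
Let $U:=\|h\|_{L^a(Q)}+\|\nabla\ell\|_{L^\infty(Q)}$ and $V:=\|h\|_{L^a(Q)}+\|\ell\|_{L^\infty(Q)}$, regarded as functions
of $(t,Q)$. By \eqref{bern}, $\|U\|_{L^q_t\ell^q}\lesssim Y$. By \eqref{bern} and \eqref{GN},
$\|\ell\|_{q_*;\infty}\lessapprox A^{q/q_*}$. Since $\|h\|_{L^a(Q)}\lessapprox1$, also $\|h\|_{q_*;a}\lessapprox Z^{q/q_*}$.
Now
$$
\frac{pq}{q_*}=q-2\qquad\text{and}\qquad\frac1{q'}=\frac1q+\frac p{q_*},
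$$
so H\"older's inequality gives
$$
\|UV^p\|_{L^{q'}_t\ell^{q'}}\lessapprox Y^{q-1}\qquad\text{and}\qquad\|U^2V^p\|_{L^1_t\ell^1}\lessapprox Y^q.
$$
Each of $\|f\|_{L^1(Q)}$, $\||\ell|^ph\|_{L^a(Q)}$, and $\|\nabla F(\ell)\|_{L^\infty(Q)}$ is $O(UV^p)$. The bounds on $e$ and
$\nabla e$ then follow from \eqref{kernel} and \eqref{bern}. They show that the terms of $\RR$ involving $e$ are
$\lessapprox ZY^{q-1}$. Every other term of $\RR$ has integral $O(U^2V^p)$ over $Q$.
\end{proof}

\subsection{Strichartz control on the high frequencies}

\begin{lemma}\label{lts}
If $Y\leq1$ and $\tau\leq1$, then $Z^q\lessapprox\tau^2+Y^{2q-2}+K$.
\end{lemma}

\begin{proof}
For every $R$ we have
$$
\|h_{\leq R}\|_\infty^4\lesssim R^{2n}\sup_x\Bigl(\int_{B(x,1/R)}|h|^2\Bigr)^2\lesssim R^{2n-3}\II(t).
$$
Let $\lambda(t)$ be the largest dyadic number with $\lambda\II(t)\leq\eta^4$, and split $h=v+w$ with $v=h_{\leq\lambda(t)}$.
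If $\II(t)=0$, then $h(t)=0$ and we take $v=w=0$. The estimate above gives
$\|v_{\leq R}\|_\infty\lesssim\eta R^{\frac{n-2}2}$ for all $R$. By Lemma~\ref{refined}, we may fix $\eta=E^{-C}$ so that
\begin{equation}\label{vsmall}
\|v(t)\|_{2^*}\leq\gamma:=cE^{-1},
\end{equation}
where $c=c(n)>0$ is as small as we please. Interpolation between $L^2$ and $L^{2^*}$ gives
\begin{equation}\label{wbound}
\|w(t)\|_r\lessapprox\II(t)^{1-n(\frac12-\frac1r)}\qquad\text{for }2\leq r\leq2^*.
\end{equation}

We have $|h|^{1+p}\lesssim|v|^p|h|$ where $|w|\leq|v|$, and $|h|^{1+p}\lesssim|w|^{1+p}$ elsewhere. By \eqref{fbound} and
Lemma~\ref{errors}, we may therefore rewrite \eqref{heq} as
\begin{equation}\label{split}
\begin{gathered}
(i\partial_t+\Delta)h=G_0+Wh+G_1,\\
\|G_0\|_{L^{q'}_{t,x}}\lessapprox Y^{q-1},\qquad|W|\lesssim|v|^p,\qquad|G_1|\lesssim|w|^{1+p}.
\end{gathered}
\end{equation}

\emph{The case $n\geq5$.} Define $r$ by $n(\frac12-\frac1r)=1-\frac1q$, that is, $\sigma=\frac{n+4}{2n(n+2)}$. As $n>4$, we have
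$\frac1{2(n-1)}<\sigma<\frac1{n+2}$. So Lemma~\ref{exotic} applies, and $r<q$. Moreover $a<r$; for $n=5$ this reads
$\frac73<\frac{35}{13}$. Let
$$
X:=\bigl(L^2_tL^{2^*}_x\cap L^q_{t,x}\bigr)+L^q_tL^{r,q}_x
$$
on $J\times\R^n$. Then $\|h\|_X<\infty$, since $h\in C^0_tH^1_x$. The spaces $L^a(\R^n)$ and $L^q(\R^n)$ both embed into
$\ell^q(L^a(Q))$, and $L^{r,q}\subset L^a+L^q$. Hence $Z\lesssim\|h\|_X$.

By \eqref{vsmall}, $\|W\|_{L^\infty_tL^{n/2}_x}\lesssim\gamma^p$. Thus multiplication by $W$ maps $L^{2^*}$ to
$L^{\frac{2n}{n+2}}$, and $L^{r,q}$ to $L^{\rho,q}$, with norm $O(\gamma^p)$. By \eqref{wbound} and $\rho\leq q$,
$$
\|G_1(t)\|_{L^{\rho,q}}\lesssim\|G_1(t)\|_\rho\lesssim\|w\|_r\|w\|_{2^*}^p\lessapprox\II(t)^{1/q}.
$$
Duhamel's formula for \eqref{split} and Lemmas~\ref{str} and \ref{exotic} now give
$$
\|h\|_X\lesssim\tau+\gamma^p\|h\|_X+E^C\bigl(Y^{q-1}+K^{1/q}\bigr).
$$
Absorbing the second term and using $q>2$ proves the claim.

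\emph{The case $n=4$.} Here $q=a=3$ and $Z=\|h\|_{L^3_{t,x}}$. By H\"older's inequality, \eqref{vsmall}, and
\eqref{wbound},
$$
\|Wh\|_{8/7}^2\lesssim\|v\|_4^3\|v\|_3\|h\|_3^2\lesssim\gamma^3\|h\|_3^3,\qquad
\|G_1\|_{8/7}^2\lesssim\|w\|_{24/7}^6\lessapprox\II(t).
$$
The operator $|\nabla|^{-1/2}P_{>1/2}$ is bounded on $L^2$ and $L^{3/2}$, and it maps $L^{8/7}$ to $L^{4/3}$. Apply it to
\eqref{split}, noting that $P_{>1/2}h=h$. Lemma~\ref{str} yields
$$
\bigl\||\nabla|^{-1/2}h\bigr\|_{L^2_tL^4_x}^2\lesssim\tau^2+\gamma^3Z^3+E^C(Y^4+K).
$$
By interpolation, $\|h\|_3^3\lesssim\||\nabla|^{-1/2}h\|_4^2\|\nabla h\|_2$. So $Z^3$ is at most $CE^{1/2}$ times the
right-hand side above, and the term $\gamma^3Z^3$ can again be absorbed.
\end{proof}

\subsection{Proof of Proposition~\ref{gap}}
Let $B:=m^2+Y^q$, and suppose that $B\leq1$.

The function $\ell-u_{\leq N_0}$ solves the Schr\"odinger equation with forcing term
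$(P_{\leq1}-P_{\leq N_0})(F(\ell)+P_{\leq2}f)$. By Lemma~\ref{errors} and \eqref{bern}, the gradient of this forcing term has
$L^{q'}_{t,x}$-norm $\lessapprox Y^{q-1}$. Lemma~\ref{str}, \eqref{mu}, and the hypotheses then give
$$
A\lessapprox\tau+Y^{q-1}.
$$
Proposition~\ref{mor} and Lemma~\ref{errors} give
$$
m^2\lessapprox\tau^2+Y^q\qquad\text{and}\qquad K\lessapprox m^3+mY^q\lesssim B^{3/2}.
$$
We combine these with Lemma~\ref{lts}, using $Y^{2q-2}\leq B^{1+\frac2{n+2}}$. The result is that
$$
B\leq1\quad\Longrightarrow\quad B\leq E^{C_1}\bigl(\tau^2+B^{1+\frac2{n+2}}\bigr)
$$
for some $C_1=C_1(n)\geq1$.

Choose $\tau=E^{-C}$ so that $E^{C_1}(4E^{C_1}\tau^2)^{\frac2{n+2}}\leq\frac14$. Then $B\leq4E^{C_1}\tau^2$ implies
$B\leq2E^{C_1}\tau^2$. The quantity $B$ depends continuously on the endpoints of $J$, and $B\leq\tau^2$ when $J=\{t_1\}$.
Hence $B\leq1$ for $J=J_0$.

In particular, $A_{J_0}(1)\leq1$ and $Z\leq1$. Finally, by \eqref{bern},
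$$
A_{J_0}(L)\lesssim A+L\|h_{\leq L}\|_{q;q}\lesssim A+L^{n+1}Z\lesssim L^{n+1}.\eqno\square
$$

\section{The counting argument}

We now prove \eqref{goal} for $n\geq4$. Fix $\tau$ as in Proposition~\ref{gap}.

\begin{lemma}\label{step}
If $A_J(N)\leq1$, then $A_J(4N)\leq\exp(E^C)$.
\end{lemma}

\begin{proof}
For $N'\leq N$ we have $A_{J'}(N')\lesssim A_{J'}(N)$ on every interval $J'$. So we can divide $J$ into $O(\tau^{-q})$ compact
intervals $J'$ on each of which $A_{J'}(N')\leq\tau$ for all $N'\leq N$. Pick $t_1\in J'$. By \eqref{mu}, there is $N'\leq N$
with $\mu_{N'}(t_1)\leq\tau$ and $\log(N/N')\lesssim E\tau^{-2}$. Proposition~\ref{gap}, with both frequencies equal to $N'$,
gives $A_{J'}(4N)\lesssim(N/N')^{n+1}$. Now sum over $J'$.
\end{proof}

Write $\mathcal S(J):=\|\nabla u\|^q_{L^q_{t,x}(J\times\R^n)}$. Note that $A_J(N)\to0$ as $N\to0$, and that
$A_J(N)^q\to\mathcal S(J)$ as $N\to\infty$. We construct intervals $I=I_0\supset I_1\supset\cdots$ and frequencies
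$N_0<N_1<\cdots$ such that $A_{I_j}(N_j)\leq\tau$. To begin, take $N_0$ sufficiently small.

Given $I_j$ and $N_j$, we stop if $\mathcal S(I_j)\leq1$. Otherwise, let $N_j^*$ be the least frequency greater than $N_j$ with
$A_{I_j}(N_j^*)>1$. Then the conclusion of Proposition~\ref{gap} fails for the pair $N_j\leq N_j^*$, so
\begin{equation}\label{left}
\sum_{N_j\leq M\leq N_j^*}\mu_M(t)^2>\tau^2\qquad\text{for \emph{every} }t\in I_j.
\end{equation}
Put $N_{j+1}:=2N_j^*$. Since $A_{I_j}(N_j^*/2)\leq1$, Lemma~\ref{step} gives $A_{I_j}(N_{j+1})\leq\exp(E^C)$. Hence $I_j$ is a
union of at most $\Gamma=\exp(E^{C'})$ compact intervals $J$ with $A_J(N_{j+1})\leq\tau$. Let $I_{j+1}$ be one of these for
which $\mathcal S(I_{j+1})\geq\mathcal S(I_j)/\Gamma$.

Suppose the construction reaches $I_k$, and take $t\in I_k$. The frequency ranges in \eqref{left} are disjoint, so
$k\tau^2\lesssim E$ by \eqref{mu}. The construction therefore stops at some $k\lesssim E\tau^{-2}$, and
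$$
\mathcal S(I)\leq\Gamma^k\mathcal S(I_k)\leq\Gamma^k\leq\exp(E^{C''}).
$$
This proves Theorem~\ref{main} for $n\geq4$.

\section{The three-dimensional case}

Let $n=3$ and $I=[t_-,t_+]$. Put $\lin(t):=e^{i(t-t_-)\Delta}u(t_-)$, and extend $u$ by setting $u=\lin$ for $t<t_-$. Then
$(i\partial_t+\Delta)u=\mathbf 1_IF(u)$ on $(-\infty,t_+]$, and \eqref{locmass} still holds.

We use two parameters. The first is $\eta:=cE^{-1/4}$, where $c$ is a small absolute constant. The second is $T$, a power of
$16$ comparable to a large power of $E$. No implicit constant depends on $T$ before Section~\ref{conclusion}.

\subsection{The setup}
Let $\gamma_N(t):=N^{-1/2}\|P_{\leq N}\lin(t)\|_\infty$, and define the set of \emph{exceptional times} at frequency $N$ by
$$
\mathcal E_N:=\Bigl\{t\in\R:\ N^2\int_{t-2TN^{-2}}^t\gamma_N(s)^8\,ds>T^{-8}\Bigr\}.
$$
Lemma~\ref{str} for the pair $(8,\frac{12}5)$ and Bernstein's inequality give
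\begin{equation}\label{L8}
\|e^{it\Delta}g\|_{L^8_tL^\infty_x}\lesssim M^{5/4}\|g\|_2\qquad\text{if $\hat g$ is supported in }|\xi|\lesssim M.
\end{equation}
Hence $N^{1/4}\|\gamma_N\|_{L^8(\R)}\lesssim\sum_{M\leq N}(M/N)^{1/4}\|\nabla u_M(t_-)\|_2$, and so
$\sum_NN^2\|\gamma_N\|_{L^8}^8\lesssim E^4$. By Chebyshev's inequality,
\begin{equation}\label{exc}
\sum_NN^2|\mathcal E_N|\lesssim T^9E^4.
\end{equation}
We will deduce \eqref{goal} from the following statement.

\begin{proposition}[No concentration at unexceptional times]\label{reg}
There are $T\leq E^C$ and $\Lambda\leq\exp(E^C)$ with the following property. If $t_*\in I$ and $t_*\notin\mathcal E_M$ for all
$N/\Lambda\leq M\leq TN$, then $\|u_N(t_*)\|_\infty\leq\eta N^{1/2}$.
\end{proposition}

\subsection{The Morawetz inequality with a free background}

\begin{lemma}\label{free}
There is $\alpha_*=E^{-C}$ with the following property. Let $t_1<t_*$ with $t_*\in I$, let
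$\ell=e^{i(t-t_1)\Delta}u_{\leq N}(t_1)$, and suppose that
$$
\alpha:=N^{1/2}\|\ell\|_{L^2([t_1,t_*];L^\infty)}\leq\alpha_*.
$$
Then on $[t_1,t_*]\cap I$,
\begin{gather*}
\|u-\ell\|_{L^\infty_tL^2_x}\lessapprox N^{-1},\qquad\|F(u)-F(\ell)\|_{L^2_tL^1_x}\lessapprox N^{-3/2},\\
\|F(\ell)\|_{L^1_tL^2_x}\lessapprox\alpha^2N^{-1}.
\end{gather*}
\end{lemma}

\begin{proof}
Rescale so that $N=1$. If $t_1<t_-$, replace $t_1$ by $t_-$; this does not change $\ell$. We use the notation of Section~3,
where now $e=F(\ell)$ and $\|h(t_1)\|_2\lessapprox1$.

Let $b(t):=\|\ell(t)\|_\infty$. By Bernstein's inequality, $\|\nabla\ell\|_\infty\lesssim b\lessapprox1$. By H\"older's inequality,
\begin{gather*}
\|F(\ell)\|_2+\|\nabla F(\ell)\|_2\lesssim b^2\|\ell\|_6^3+b^4\|\nabla\ell\|_2\lessapprox b^2,\\
\|h\|_5^5\leq\|h\|_4^2\|h\|_6^3\lessapprox\II(t)^{1/2}.
\end{gather*}
The first line gives the bound on $F(\ell)$. Together, the two lines give
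$$
\RR\lessapprox\alpha K^{1/2}+\alpha^2(m+m^2)
$$
on any interval $J=[t_1,t]$ with $t\leq t_*$.

If $\RR\leq1$, then $m+K\lessapprox1$ by Proposition~\ref{mor}. It follows that $\RR\lessapprox\alpha$, and so $\RR\leq\frac12$ for
a suitable choice of $\alpha_*$. By continuity in $t$, we conclude that $m+K\lessapprox1$ on $[t_1,t_*]$. Finally, by
\eqref{fbound},
$$
\|f\|_1\lesssim\|h\|_5^5+b\|h\|_2\|\ell\|_6^3\lessapprox\II(t)^{1/2}+b(t),
$$
and the right-hand side has $L^2_t$-norm $\lessapprox1$.
\end{proof}

\subsection{Proof of Proposition~\ref{reg}}

\emph{Step 1: the choice of a starting scale.} Let $\omega_\varrho(g):=\sup_x\|g\|_{L^2(B(x,\varrho))}$. By Bernstein's inequality,
$$
\varrho^{-1}\omega_{2\varrho}(g)\lesssim\sum_M\min\bigl\{(M\varrho)^{-1},(M\varrho)^{1/2}\bigr\}\|\nabla g_M\|_2.
$$
For $g=u(t_*)$, the sum of the squares of the right-hand side over dyadic $\varrho$ is $O(E)$. So
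$\omega_{2\varrho}(u(t_*))\leq T^{-7}\varrho$ for all but $O(ET^{14})$ dyadic $\varrho$. Take $\Lambda=2^{CET^{14}}$. Then this
inequality holds with $\varrho=T^4/N_0$ for some $N_0\in[N/\Lambda,N]$. Rescale so that $N_0=1$. We now have $N\geq1$,
$$
\omega_{2T^4}(u(t_*))\leq T^{-3},\qquad\text{and}\qquad t_*\notin\mathcal E_M\ \text{ for }1\leq M\leq TN.
$$
For $k\geq0$ put
$$
N_k:=2^k,\qquad d_k:=TN_k^{-2},\qquad[g]_k:=N_k^{1/2}\|P_{\leq N_k}g\|_{L^2([t_*-2d_k,t_*];L^\infty)}.
$$
We consider only those $k$ with $N_k\leq TN$. By H\"older's inequality, with norms taken over $[t_*-2d_k,t_*]$,
\begin{equation}\label{holder}
[g]_k\lesssim T^{1/2}N_k^{-1/2}\|g\|_{L^\infty_{t,x}}\quad\text{and}\quad
[g]_k\lesssim T^{3/8}N_k^{-1/4}\|P_{\leq N_k}g\|_{L^8_tL^\infty_x}.
\end{equation}
In particular, $t_*\notin\mathcal E_{N_k}$ implies $[\lin]_k\lesssim T^{-5/8}$.

\emph{Step 2: the distant past.} Let $t_0:=t_*-2T$ and $U(t):=e^{i(t-t_0)\Delta}u(t_0)$. We claim that
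\begin{equation}\label{U}
[U]_k\lessapprox T^{-1/2}.
\end{equation}
Apply \eqref{locmass} with a cutoff of radius $T^4$, first to $u$ from $t_*$ back to $t_0$, and then to $U$ forward from $t_0$.
This gives $\omega_{T^4}(U(t))\lessapprox T^{-3}$ for $t\in[t_0,t_*]$. Consequently,
$$
\|P_{\leq T}U(t)\|_\infty\lesssim T^{3/2}\omega_{1/T}(U(t))\lessapprox T^{-3/2}\qquad\text{for }t\in[t_0,t_*].
$$
By \eqref{holder}, this already proves \eqref{U} for $k=0$.

Next, $\|u(\cdot+y)-u\|_3\lesssim|y|^{1/2}E^{1/2}$, by interpolation between $L^2$ and $L^6$. H\"older's inequality then gives
$\|F(u)(\cdot+y)-F(u)\|_1\lessapprox|y|^{1/2}$, and therefore $\|P_{>T}F(u)\|_1\lessapprox T^{-1/2}$. By Duhamel's formula and the
dispersive inequality, for $t\geq t_0+T$,
$$
\|P_{>T}(U-\lin)(t)\|_\infty\lessapprox T^{-1/2}\int_{-\infty}^{t_0}(t-s)^{-3/2}\,ds\lesssim T^{-1}.
$$
For $k\geq1$ we have $t_*-2d_k\geq t_0+T$. So \eqref{U} follows from \eqref{holder} and the decomposition
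$U=P_{\leq T}U+P_{>T}(U-\lin)+P_{>T}\lin$.

\emph{Step 3: induction on scales.} We construct times $t_k\in[t_*-2d_k,t_*-d_k]$ such that the free waves
$\ell_k:=e^{i(t-t_k)\Delta}u_{\leq N_k}(t_k)$ satisfy
\begin{equation}\label{ind}
\alpha_k:=N_k^{1/2}\|\ell_k\|_{L^2([t_k,t_*];L^\infty)}\leq T^{-2/5}.
\end{equation}
Such times necessarily increase with $k$. We require $T^{-2/5}\leq\alpha_*$. For $k=0$, \eqref{ind} follows from \eqref{U} when
$T$ is large.

Suppose that $t_0,\dots,t_{k-1}$ have been chosen. For $j<k$, Lemma~\ref{free} applies to $\ell_j$ and to
$f_j:=F(u)-F(\ell_j)$. For any choice of $t_k$, Duhamel's formula reads
$$
\ell_k(t)=P_{\leq N_k}\Bigl(U(t)-i\sum_{j<k}\int_{[t_j,t_{j+1}]\cap I}e^{i(t-s)\Delta}\bigl(F(\ell_j)+f_j\bigr)(s)\,ds\Bigr).
$$
The term $U$ is controlled by \eqref{U}. We estimate the contributions of the other terms to $\alpha_k$.

(a) The integral involving $F(\ell_j)$ is a free wave. It has frequency at most $10N_j$ and $L^2_x$-norm
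$\lessapprox T^{-4/5}N_j^{-1}$. By \eqref{L8} and \eqref{holder}, its contribution is
$$
\lessapprox T^{\frac38-\frac45}(N_j/N_k)^{1/4}=T^{-17/40}(N_j/N_k)^{1/4}.
$$

(b) Let $j\leq k-2$. If $s\leq t_{j+1}$ and $t\geq t_*-2d_k$, then $t-s\geq d_j/8$. By the dispersive inequality and
Cauchy--Schwarz, the integral involving $f_j$ is therefore bounded pointwise by
$$
Cd_j^{-1}\|f_j\|_{L^2_tL^1_x}\lessapprox T^{-1}N_j^{1/2}.
$$
By \eqref{holder}, its contribution is $\lessapprox T^{-1/2}(N_j/N_k)^{1/2}$.

(c) The term $f_{k-1}$ determines the choice of $t_k$. Let $H(s):=\|f_{k-1}(s)\|_1$ on $[t_{k-1},t_*]\cap I$, and let $H=0$
elsewhere. Then $\|H\|_{L^2}\lessapprox N_k^{-3/2}$. The operator $P_{\leq N_k}e^{it\Delta}$ maps $L^1$ to $L^\infty$ with norm
$O((N_k^{-2}+|t|)^{-3/2})$. So at time $t=t_k+r$, $r\geq0$, the term in question is $O(\Phi(t_k,r))$ in $L^\infty_x$, where
$$
\Phi(t',r):=\int_0^\infty(N_k^{-2}+r+s)^{-3/2}H(t'-s)\,ds.
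$$
By Young's inequality in $t'$,
$$
\int_0^{2d_k}\int_\R\Phi(t',r)^2\,dt'\,dr\leq4\|H\|_{L^2}^2\int_0^{2d_k}\frac{dr}{N_k^{-2}+r}\lessapprox N_k^{-3}\log T.
$$
Hence we can choose $t_k\in[t_*-2d_k,t_*-d_k]$ so that
$$
N_k\int_0^{2d_k}\Phi(t_k,r)^2\,dr\lessapprox\frac{N_k^{-2}\log T}{d_k}=\frac{\log T}T.
$$

Summing over $j$, we obtain $\alpha_k\lessapprox T^{-17/40}$, with a constant independent of $k$. Since $\frac{17}{40}>\frac25$,
this gives \eqref{ind} when $T$ is a sufficiently large power of $E$.

\emph{Step 4: the estimate at time $t_*$.} Take $k$ with $N_k=T^{1/4}N$. By Lemma~\ref{free} and Bernstein's inequality,
$$
\|P_N(u-\ell_k)(t_*)\|_\infty\lessapprox N^{3/2}N_k^{-1}=T^{-1/4}N^{1/2}.
$$
For $|r|\leq N_k^{-2}$, the kernel of $e^{ir\Delta}P_{\leq2N_k}$ is uniformly bounded in $L^1$. Thus
$\|\ell_k(t_*)\|_\infty\lesssim\|\ell_k(t)\|_\infty$ for $t\in[t_*-N_k^{-2},t_*]$. Averaging over these $t$ gives
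$$
\|\ell_k(t_*)\|_\infty\lesssim\alpha_kN_k^{1/2}\leq T^{\frac18-\frac25}N^{1/2}.
$$
So $\|u_N(t_*)\|_\infty\lessapprox T^{-1/4}N^{1/2}$. This is at most $\eta N^{1/2}$ when $T$ is a sufficiently large power of $E$.
\qed

\subsection{Conclusion of the proof}\label{conclusion}
For $t\in I$, let $\lambda(t)$ be the largest $N$ with $\|u_N(t)\|_\infty>\eta N^{1/2}$. If there is no such $N$, set
$\lambda(t)=0$ and $u_{\leq\lambda(t)}=0$. Note that $\lambda(t)$ is finite, because
$N^{-1/2}\|u_N\|_\infty\lesssim\|\nabla u_N\|_2\to0$ as $N\to\infty$. By Proposition~\ref{reg} and \eqref{exc},
$$
\int_I\lambda(t)^2\,dt\leq\sum_NN^2\sum_{N/\Lambda\leq M\leq TN}|\mathcal E_M|
\lesssim\Lambda^2\sum_MM^2|\mathcal E_M|\leq\exp(E^C).
$$
Lemma~\ref{refined} gives $\|u_{>\lambda}\|_6\lesssim\eta^{2/3}E^{1/6}$, and Bernstein's inequality gives
$\|u_{\leq\lambda}\|_{12}\lesssim\lambda^{1/4}E^{1/2}$. Therefore
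\begin{align*}
\|\nabla F(u)\|_{6/5}&\lesssim\|u_{>\lambda}\|_6^4\|\nabla u\|_6+\|u_{\leq\lambda}\|_{12}^4\|\nabla u\|_2\\
&\lesssim\eta^{8/3}E^{2/3}\|\nabla u\|_6+E^{5/2}\lambda(t).
\end{align*}
By the choice of $\eta$, the first term can be absorbed in the endpoint Strichartz inequality. We obtain
$\|\nabla u\|_{L^2_tL^6_x(I\times\R^3)}\leq\exp(E^C)$. Interpolating with the bound in $L^\infty_tL^2_x$ gives \eqref{goal}. This
completes the proof of Theorem~\ref{main}.

\appendix
\section{A lower bound}

We prove Proposition~\ref{lower}. Fix a nonzero $\phi\in C_c^\infty(B(0,1))$ and a cutoff $\chi$ that equals $1$ on $B(0,1)$. For
large $E$, choose $\beta>0$ so that $u_0=\beta\phi$ has energy $E$. Then $\beta\sim E^{\frac{n-2}{2n}}$. By \eqref{locmass},
$\|\chi u(t)\|_2\gtrsim\beta$ for $|t|\leq c\beta E^{-1/2}$. By H\"older's inequality, $\|u(t)\|_{q_*}\gtrsim\beta$ at these times.
Hence
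$$
S(u)\gtrsim\beta^{q_*+1}E^{-1/2}\sim E^{\frac{3n+2}{2n}-\frac12}=E^{1+\frac1n}.\eqno\square
$$

\end{document}
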